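\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hcentering,textwidth=138mm,top=25mm,bottom=24mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{priorresult}{Theorem}
\renewcommand{\thepriorresult}{\Alph{priorresult}}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Nzero}{\mathbb{N}_0}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title[The Erd\H{o}s--Tur\'an problem for two close sequences]
{The Erd\H{o}s--Tur\'an problem for two close sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given \(\eps>0\), we construct sets \(A=\{a_1<a_2<\cdots\}\) and
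\(B=\{b_1<b_2<\cdots\}\) of nonnegative integers with
\[
 a_\nu-b_\nu=O_\eps(\nu^{\eps})
 \qquad\text{and}\qquad
 1\le r_{A,B}(n)\ll_\eps1\quad(n\ge0),
\]
where \(r_{A,B}(n)\) is the number of ways to write \(n=a+b\) with
\(a\in A\) and \(b\in B\).  This disproves a conjecture of Erd\H{o}s
and S\'ark\"ozy, by which \(a_\nu/b_\nu\to1\) should already force
an eventually positive representation function to be unbounded.
Such sets exist with bounded differences \(a_\nu-b_\nu\) if and only
if the Erd\H{o}s--Tur\'an conjecture is false.
\end{abstract}
\maketitle

\section{Introduction}

Write \(\Nzero\) for the set of nonnegative integers.  If
\(A=\{a_1<a_2<\cdots\}\) and \(B=\{b_1<b_2<\cdots\}\) are infinite
subsets of \(\Nzero\), put
\[
 r_{A,B}(n)=\#\{(a,b)\in A\times B:a+b=n\}.
\]
Erd\H{o}s and Tur\'an \cite{ET} conjectured that \(r_{A,A}\) is
unbounded whenever it is eventually positive.  For two unrelated sets
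this fails.  If \(A\) consists of the sums of distinct even powers of
\(2\), and \(B\) of the sums of distinct odd powers, then
\(r_{A,B}(n)=1\) for all \(n\).  In that example \(b_\nu=2a_\nu\).
Erd\H{o}s and S\'ark\"ozy proposed that such behavior disappears
when the two sequences grow alike.

\begin{conjecture}[{Erd\H{o}s and S\'ark\"ozy; see \cite[Problem~1145]{Bloom}}]
If \(a_\nu/b_\nu\to1\) and \(r_{A,B}(n)\ge1\) for all large \(n\),
then \(r_{A,B}\) is unbounded.
\end{conjecture}

Some evidence comes from the theorem of Erd\H{o}s and Fuchs
\cite{EF}, which does extend from one sequence to two close ones.

\begin{priorresult}[\cite{Sarkozy}]\label{thm:sarkozy}
If \(a_\nu-b_\nu=o(a_\nu^{1/2}/\log a_\nu)\), then there is no
\(c>0\) for which
\[
 \sum_{h\le n}r_{A,B}(h)=cn+o\bigl(n^{1/4}(\log n)^{-1/2}\bigr).
\]
\end{priorresult}

Dai and Pan \cite{DP} excluded the error term \(o(n^{1/4})\) under
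the hypothesis \(a_\nu-b_\nu=o(a_\nu^{1/4})\).

Finite groups point the other way.  Ruzsa \cite{Ruzsa} used unions
of parabolas to obtain finite bases with boundedly many
representations, and Chen gave an explicit bound for all cyclic groups.

\begin{priorresult}[\cite{Chen}]
Every group \(\Z/m\Z\) has a subset \(P\) such that each residue has
between \(1\) and \(288\) ordered representations as a sum of two
elements of \(P\).
\end{priorresult}

See Ding, Sun and Zhao \cite{DSZ} for recent work on the constant.
These constructions concern one scale at a time.  In an infinite set
one must also control the sums of elements from different scales.
We do this for two sets whose terms differ by an arbitrarily small
power.

\begin{theorem}\label{thm:main}
For each \(\eps>0\) there are infinite sets \(A,B\subseteq\Nzero\)
and a constant \(C\) such that
\begin{equation}\label{eq:main}
 1\le r_{A,B}(n)\le C\quad(n\ge0),
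 \qquad |a_\nu-b_\nu|\le C\nu^\eps\quad(\nu\ge1).
\end{equation}
The sets also satisfy \(a_\nu\asymp_\eps b_\nu\asymp_\eps\nu^2\) for
large \(\nu\).
\end{theorem}

The conjecture is therefore false, and we know of no earlier
counterexample.  For sequences of this size its hypothesis allows
differences \(o(\nu^2)\), while the average gap between consecutive
terms has order \(\nu\).  The differences in \eqref{eq:main} are much
smaller than both.  For \(\eps<1\), Theorem~\ref{thm:sarkozy} shows
that \(r_{A,B}\) cannot be made eventually constant.  We do not
settle the case \(\eps=0\), which is the Erd\H{o}s--Tur\'an problem
itself (Proposition~\ref{prop:zero}).

Our sampling resembles the paired model of Yang
and Zhao \cite{YZ} and of Guo and Yan \cite{GY}.  One random draw
moves several points together, in such a way that the movements
cancel in the main count.  Independence between draws is needed only
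for what remains.  In those papers a draw moves two points in
opposite directions, and the first-order term cancels.  Here a draw
translates one factor of a tiling, so the number of solutions in the
corresponding digits does not change at all.  We use this free
randomness to give \(A\) and \(B\) the same distribution and to make
sums of very unequal elements rare.  Opposite displacements also
occur in Lemma~\ref{lem:parabola}, which is a version of Ruzsa's
construction.  Finite bases were used as digit sets in a mixed radix
expansion by Jain, Pham, Sawhney and Zakharov \cite{JPSZ}.  The proof
below does not rely on the results of these papers.

We may assume \(\eps\le1/10\).  From now on \(\eps\) is fixed, and
constants implied by \(O\), \(\ll\) and \(\asymp\) may depend on it
unless they are called absolute.

\section{The random construction}\label{sec:construction}

We use a mixed radix expansion with radices \(g_1,g_2,\ldots\in\{2,3\}\).
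Write \(Q_t=g_1\cdots g_t=2^{\alpha_t}3^{\beta_t}\), with \(Q_0=1\).
Take \(g_{t+1}=2\) if \(2^{\alpha_t}\le3^{\beta_t}\), and
\(g_{t+1}=3\) otherwise.  By induction,
\(1/3<2^{\alpha_t}/3^{\beta_t}\le2\).  For \(0\le s\le t\), factor
\[
 m(s,t)=Q_t/Q_s=q(s,t)\,q'(s,t),
\]
where \(q(s,t)\) is a power of \(2\) and \(q'(s,t)\) is a power of
\(3\).  Then
\begin{equation}\label{eq:balance}
 \frac16\le\frac{q(s,t)}{q'(s,t)}\le6,
\end{equation}
so both factors are within an absolute constant factor of
\(m(s,t)^{1/2}\).

Each residue modulo \(m(s,t)\) has a unique expansion
\[
 \sum_{s<l\le t}c_l\,Q_{l-1}/Q_s,\qquad 0\le c_l<g_l .
\]
Let \(U(s,t)\) be the set of residues with \(c_l=0\) whenever
\(g_l=3\), and \(V(s,t)\) the set with \(c_l=0\) whenever \(g_l=2\).
Let \(\overline U(s,t)\) be the subgroup of multiples of \(q'(s,t)\),
and \(\overline V(s,t)\) the subgroup of multiples of \(q(s,t)\).
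Thus \(U\) and \(\overline U\) have \(q\) elements, and \(V\) and
\(\overline V\) have \(q'\) elements.  For \(s\le t'\le t\), reduction
modulo \(m(s,t')\) maps each of these four sets onto the
corresponding set for \((s,t')\).

The reason for using coprime radices is that the digit sets and the
subgroups can be combined freely.

\begin{lemma}\label{lem:tiling}
Let \(T\) be \(U(s,t)\) or \(\overline U(s,t)\), and let \(T'\) be
\(V(s,t)\) or \(\overline V(s,t)\).  Every residue modulo \(m(s,t)\)
is the sum of an element of \(T\) and an element of \(T'\) in exactly
one way.
\end{lemma}

\begin{proof}
For the pair \((U,V)\) this is the uniqueness of the expansion.
The weights \(Q_{l-1}/Q_s\) with \(g_l=2\) are, in order, odd
multiples of \(1,2,4,\ldots\).  Hence \(U\) is a complete residue
system modulo \(q\).  So is \(\overline U\), because \(q\) and \(q'\)
are coprime.  This settles the two pairs containing \(\overline V\).
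In the same way \(V\) is a complete residue system modulo \(q'\),
which settles \((\overline U,V)\).
\end{proof}

Most digits of \(A\) and \(B\) must be taken from a common set.
The next lemma provides one that also combines well with the two
subgroups.

\begin{lemma}\label{lem:parabola}
There is an absolute constant \(C_0\) with the following property.
For all \(s\le t\) there is a set \(P\) of residues modulo
\(m(s,t)\) such that \(P+P\) contains every residue and
\[
 |P\cap(n-T)|\le C_0
 \qquad\text{for all \(n\) and all }
 T\in\{P,\overline U(s,t),\overline V(s,t)\}.
\]
\end{lemma}

\begin{proof}
Put \(L=\max(q,q',11)\) and choose a prime \(p\in[L,2L]\).  By
\eqref{eq:balance}, \(p\le22\min(q,q')\).  Let \(\chi\) be the
quadratic character of \(\F_p\), and for \(u\ne0\) put
\[
 \Pi_u=\{(uz,uz^2):z\in\F_p\}.
\]
Suppose that \(uv(u+v)\ne0\).  The pair \((z,z')\) can be recovered
from \(uz+vz'\) and \(z-z'\), and
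\[
 (u+v)(uz^2+vz'^2)-(uz+vz')^2=uv(z-z')^2 .
\]
Consequently a point \((\xi,\eta)\) has exactly
\begin{equation}\label{eq:parabola-count}
 1+\chi(uv)\,\chi\bigl((u+v)\eta-\xi^2\bigr)
\end{equation}
representations in \(\Pi_u+\Pi_v\).

Since \(\sum_d\chi(1-d^2)=-\chi(-1)\), at least \((p-3)/2\ge4\)
values of \(d\) have \(\chi(1-d^2)=-1\).  Choose one with
\(d\ne\pm2\).  Passing from \((u,v)=(1,1)\) to \((1+d,1-d)\) keeps
\(u+v\) fixed and changes the sign of \(\chi(uv)\).  The two
counts \eqref{eq:parabola-count} therefore add up to \(2\).  Put
\(S=\Pi_1\cup\Pi_{1+d}\cup\Pi_{1-d}\).  No two of the three
parameters have sum zero, so each point of \(\F_p^2\) has between
\(1\) and \(18\) representations in \(S+S\).  Each horizontal or
vertical line meets \(S\) in at most six points.

Let \(\widetilde S\) consist of the integer points of \([-p,p)^2\)
that reduce into \(S\).  Let \(P\) be its image in
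\(\Z/q\Z\times\Z/q'\Z\cong\Z/m(s,t)\Z\).  Any integer point of
\([0,p)^2\) lies in \(\widetilde S+\widetilde S\): lift a
representation to \([0,p)^2\), and subtract \(p\) from coordinates of
one summand where necessary.  As \(p\ge q,q'\), the set \(P+P\)
contains every residue.

A residue modulo \((q,q')\) has an absolutely bounded number of
lifts to \([-2p,2p)^2\), and each lift has at most \(18\cdot16\)
representations in \(\widetilde S+\widetilde S\).  This treats
\(T=P\).  A coset of \(\overline U\) or \(\overline V\) prescribes one
coordinate modulo \(q'\) or \(q\).  Its preimage in \([-p,p)^2\)
lies on an absolutely bounded number of horizontal or vertical lines,
each containing at most twelve points of \(\widetilde S\).
\end{proof}

We now group the digits into blocks.  Put \(\delta=\eps/14\), and
choose the integer \(w\) so that
\begin{equation}\label{eq:w}
 6\delta\le(1+\delta)^{-w}<6\delta(1+\delta).
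\end{equation}
Then \(w\ge5\).  Set \(j_0=0\), and for \(i\ge1\) let \(j_i\) be the
least \(j\) with \(\log Q_j\ge(1+\delta)^i\).  Block \(i\) consists of
the digit positions in \((j_{i-1},j_i]\).  Write
\[
 M_i=Q_{j_i},\qquad m_i=M_i/M_{i-1}.
\]
Denote by \(U_i,V_i,\overline U_i,\overline V_i\) the four sets for
\((j_{i-1},j_i)\), and by \(P_i\) a set given by
Lemma~\ref{lem:parabola}.  We have
\begin{equation}\label{eq:sizes}
 M_i\asymp\exp\bigl((1+\delta)^i\bigr),\qquad
 m_i\asymp M_i^{\delta/(1+\delta)}.
\end{equation}
In particular, \(m_i\ll m_{i'}\) for \(i\le i'\).  Fix \(k_0>w\) such
that \(m_i>1\) for all \(i>k_0-w\).  We call an integer
\(j\ge j_{k_0}\) a \emph{scale}.  Its \emph{level} is the integer
\(k\ge k_0\) with \(j_k\le j<j_{k+1}\).

For an integer \(x\ge0\), let \(x_{<i}\) be its least nonnegative
residue modulo \(M_{i-1}\), and let \(x_i\) be the residue of
\(\lfloor x/M_{i-1}\rfloor\) modulo \(m_i\).  For all \(k\ge k_0\),
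\(k-3\le i\le k\) and \(0\le z<M_{i-1}\), take mutually independent
draws
\[
 \theta_{k,i}(z),\qquad\theta'_{k,i}(z).
\]
They are uniform modulo \(m_i\) when \(i<k\), and uniform modulo
\(m_km_{k+1}\) when \(i=k\).  Let \(X_k\) be the set of
\(x\in[0,M_{k+1})\) satisfying
\begin{align}
 x_i&\in\overline U_i &&(1\le i\le k-w),\label{eq:c1}\\
 x_i&\in P_i &&(k-w<i\le k-4),\label{eq:c2}\\
 x_i&\in\overline U_i+\theta_{k,i}(x_{<i})
       &&(k-3\le i\le k-1),\label{eq:c3}\\
 \lfloor x/M_{k-1}\rfloor&\in U(j_{k-1},j_{k+1})+\theta_{k,k}(x_{<k})
       &&\text{modulo }m_km_{k+1}.\label{eq:c4}
\end{align}
Define \(Y_k\) in the same way, with \(V,\overline V,\theta'\) in
place of \(U,\overline U,\theta\), and with the same sets \(P_i\).

The two sets have different deterministic conditions only in
\eqref{eq:c1}, which concerns a small proportion of the digits.
The digit set in \eqref{eq:c4} will keep neighboring scales apart.
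We have no good bound for its intersections with translates of
\(P_i\), and the subgroups in \eqref{eq:c3} serve as a buffer between
the two.

For \(t\le j_{k+1}\), let \(X_k(t)\) and \(Y_k(t)\) be the reductions
of \(X_k\) and \(Y_k\) modulo \(Q_t\).  If \(t=j_h\) with \(h\le k-1\),
then \(X_k(t)\) is described by the conditions with \(i\le h\).
If \(t\ge j_{k-1}\), it is described by
\eqref{eq:c1}--\eqref{eq:c3} together with
\begin{equation}\label{eq:c5}
 \lfloor x/M_{k-1}\rfloor\in U(j_{k-1},t)+\theta_{k,k}(x_{<k})
 \qquad\text{modulo }m(j_{k-1},t).
\end{equation}
The following bounds hold for every outcome of the draws.

\begin{lemma}\label{lem:count}
Let \(n\) be an integer.
\begin{enumerate}
\item[(a)] Let \(j\) be a scale of level \(k\), and let
\(0\le h\le k-1\).  Every solution of \(x+y\equiv n\pmod{M_h}\) in
\(X_k(j_h)\times Y_k(j_h)\) lifts to a solution modulo \(Q_j\) in
\(X_k(j)\times Y_k(j)\).  In particular, taking \(h=0\), there is a
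solution modulo \(Q_j\).
\item[(b)] Let \(k_0\le k'\le k\).  Suppose that \(t=j_h\) for some
\(h\le k'\), or that \(j_{k'}\le t\le j_{k'+1}\).  The number of
solutions of \(x+y\equiv n\pmod{Q_t}\) in \(X_k(t)\times Y_{k'}(t)\) is
\[
 O(1)\quad\text{if }k'\ge k-3,\qquad
 O\bigl((m_{k'}m_{k'+1})^{1/2}\bigr)\quad\text{in all cases}.
\]
The same holds with \(X\) and \(Y\) interchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We work upward through the blocks.  Once \(x_{<i}\) and \(y_{<i}\)
are known, so are the carry into block \(i\) and the draws that act
on it.  The congruence then prescribes \(x_i+y_i\).

For (a), Lemmas~\ref{lem:tiling} and~\ref{lem:parabola} give a
solution in each block \(i\le k-1\), whatever the translations are.
Lemma~\ref{lem:tiling} then solves \eqref{eq:c5} and its analogue
for \(y\), with \(t=j\).

For (b), observe that fixing \(x_{<i}\) confines \(x_i\) to a
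translate of a set \(T_i\).  This set is \(P_i\) for
\(k-w<i\le k-4\), is \(U_i\) for \(i\in\{k,k+1\}\), and is
\(\overline U_i\) otherwise.  For \(i=k+1\) this follows from
\(U(j_{k-1},j_{k+1})=U_k+m_kU_{k+1}\), because \(x_{<k+1}\) determines
the summand from \(U_k\).  Likewise \(y_i\) is confined to a
translate of a set \(T_i'\), defined using \(V\), \(\overline V\)
and the level \(k'\).  Only block \(k'+1\) can be cut short by
\(t\), and in that case we reduce both sets modulo \(m(j_{k'},t)\).

The number of choices in block \(i\) is at most the largest number
of representations of a residue in \(T_i+T_i'\).  If neither set is
\(P_i\), this is \(1\), by Lemma~\ref{lem:tiling}.  If one is \(P_i\)
and the other is \(P_i\), \(\overline U_i\) or \(\overline V_i\), the
block is complete and the number is at most \(C_0\).  There are at
most \(2w\) blocks of this kind.  If \(T_i=U_i\), then \(i\ge k\ge k'\)
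and \(T_i'=V_i\).  So the only remaining case is \(T_i=P_i\),
\(T_i'=V_i\).  It requires \(i\in\{k',k'+1\}\) and \(i\le k-4\), and
it gives at most \(|V_i|\ll m_i^{1/2}\) choices.  Multiplying the
bounds proves (b).  The argument is symmetric in \(X\) and \(Y\).
\end{proof}

It remains to place these periodic patterns among the integers.
For a positive integer \(J\), put \(G_j=m(j,j+J)\), so that
\(2^J\le G_j\le3^J\).  Let \(\mathcal L_j\) be the set of
\(l\in[0,G_j)\) such that
\begin{equation}\label{eq:L}
 l\notin\bigl((U-U)\cup(V-V)\bigr)+\{-1,0,1\}
 \qquad\text{modulo }G_j,
\end{equation}
where \(U=U(j,j+J)\) and \(V=V(j,j+J)\).  A difference of two binary
digits has three possible values, and a difference of two ternary
digits has five.  Hence
\[
 |U-U|\le q(j,j+J)^{\log3/\log2},\qquad
 |V-V|\le q'(j,j+J)^{\log5/\log3}.
\]
Both exponents are less than \(8/5\).  By \eqref{eq:balance},
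condition \eqref{eq:L} excludes \(O(G_j^{4/5})\) values, with an
absolute constant.  We fix an absolute \(J\ge7\) for which it
excludes at most \(G_j/10\) values, for every \(j\).  The value
\(l=0\) is always excluded.

For a scale \(j\) of level \(k\), define
\[
 \begin{aligned}
 A_j&=\{x+lQ_j:x\in X_k(j),\ l\in\mathcal L_j\},\\
 B_j&=\{y+lQ_j:y\in Y_k(j),\ l\in\mathcal L_j\},
 \end{aligned}
\]
with \(x,y\) taken in \([0,Q_j)\).  Then
\begin{equation}\label{eq:range}
 A_j\cup B_j\subseteq[Q_j,Q_{j+J}).
\end{equation}
Put \(A^\ast=\bigcup_jA_j\) and \(B^\ast=\bigcup_jB_j\).

Besides the first Borel--Cantelli lemma, we need only the following
standard tail estimates.

\begin{lemma}\label{lem:tails}
Let \(Z\) be a finite sum of independent indicator variables, and
let \(\mu=\E Z\).  For every integer \(R\ge1\),
\[
 \Prob(Z\ge R)\le\mu^R,\qquad
 \Prob\bigl(Z\notin[\mu/2,2\mu]\bigr)\le2e^{-\mu/8}.
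\]
\end{lemma}

\begin{proof}
The first estimate is a union bound over sets of \(R\) indicators.
For the second, use \(\E e^{\lambda Z}\le\exp(\mu(e^\lambda-1))\)
and Markov's inequality with \(\lambda=\pm\log2\).  The two tails
are at most \(e^{-(2\log2-1)\mu}\) and \(e^{-(1-\log2)\mu/2}\).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first show that \(r_{A^\ast,B^\ast}\) is eventually positive and,
almost surely, bounded.  We then compare the two sets on short
intervals, and finally adjust them so that their elements can be
matched one to one.

Let \(n\) be large, and choose the scale \(j\) with
\(Q_{j+J-1}<n\le Q_{j+J}\).  Let \(k\) be its level.
Lemma~\ref{lem:count}(a) gives \(x\in X_k(j)\) and \(y\in Y_k(j)\) with
\[
 n=x+y+lQ_j,\qquad G_j/4\le G_j/3-2<l\le G_j .
\]
There are \(l-1>G_j/5\) ways to write \(l=l_1+l_2\) with positive
integers \(l_1,l_2\).  At most \(G_j/5\) of them use an integer outside
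\(\mathcal L_j\).  Any other choice gives
\begin{equation}\label{eq:cover}
 n=(x+l_1Q_j)+(y+l_2Q_j)\in A_j+B_j .
\end{equation}
Thus \(A^\ast+B^\ast\) contains all large integers, for every outcome
of the draws.

For the upper bound, consider representations
\begin{equation}\label{eq:rep}
 n=a+b,\qquad a\in A_j,\quad b\in B_{j'},\quad j'\le j .
\end{equation}
Those with \(j'>j\) are treated by interchanging the roles of the two
sets.  By \eqref{eq:range} we have \(Q_j\le n<2Q_{j+J}\), which leaves
at most \(J+1\) values of \(j\) for a given \(n\).  We therefore fix
\(n\) and \(j\).  Let \(k\) and \(k'\) denote the levels of \(j\) and
\(j'\).  We call \eqref{eq:rep} \emph{near} if \(k'\ge k-1\), and
\emph{far} if \(k'\le k-2\).

Near representations can be bounded without using randomness.  For
one value of \(j'\), Lemma~\ref{lem:count}(b) with \(t=j'\) leaves
\(O(1)\) residues \(b\) modulo \(Q_{j'}\).  Each residue gives at most
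\(3^J\) elements of \(B_{j'}\).  So each near scale contributes
\(O(1)\) representations, and we must show that only \(O(1)\) near
scales contribute at all.

Apply Lemma~\ref{lem:count}(b) with \(t=j_{k-1}\), once for \(k'=k\)
and once for \(k'=k-1\).  It shows that \(a_{<k}\) takes \(O(1)\)
values as we run over all near representations.  Fix one such value
\(z\).  We claim that there cannot be two near representations
\(n=a+b=\tilde a+\tilde b\) with
\begin{equation}\label{eq:two-reps}
 \begin{gathered}
 a,\tilde a\in A_j,\qquad a_{<k}=\tilde a_{<k}=z,\\
 b\in B_{j'},\qquad \tilde b\in B_{j''},\qquad
 j''+J\le j'\le j-J .
 \end{gathered}
\end{equation}
Indeed, both \(a\) and \(\tilde a\) are moved by the same draw
\(\theta_{k,k}(z)\), which cancels in their difference.  By
\eqref{eq:c5},
\[
 \tilde a-a\equiv M_{k-1}(\tilde u-u)\pmod{Q_j},
 \qquad u,\tilde u\in U(j_{k-1},j).
\]
Since \(j_{k-1}\le j'\) and \(j'+J\le j\), we may reduce modulo
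\(Q_{j'+J}\) and separate the digits in positions up to \(j'\).  This
gives
\[
 \tilde a-a\equiv Q_{j'}(\tilde u_1-u_1)+e\pmod{Q_{j'+J}},
 \qquad u_1,\tilde u_1\in U(j',j'+J),\quad |e|<Q_{j'} .
\]
On the other hand, \(0\le\tilde b<Q_{j''+J}\le Q_{j'}\), and hence
\[
 \tilde a-a=b-\tilde b=lQ_{j'}+e',
 \qquad l\in\mathcal L_{j'},\quad |e'|<Q_{j'} .
\]
It follows that \(e-e'\) is a multiple of \(Q_{j'}\) of absolute value
less than \(2Q_{j'}\).  Therefore
\[
 l\in\tilde u_1-u_1+\{-1,0,1\}\qquad\text{modulo }G_{j'},
\]
contrary to \eqref{eq:L}.  This proves the claim.

For each \(z\), the contributing scales \(j'\le j-J\) thus lie among
\(J\) consecutive integers.  There are at most \(J\) further scales in
\((j-J,j]\).  Hence the number of near representations is \(O(1)\).

For far representations we use the draws.  There are two cases, and
we attach an integer \(h\) to each:
\[
 h=k-1\quad\text{if }k'\in\{k-3,k-2\},\qquad
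 h=k-3\quad\text{if }k'\le k-4 .
\]
In both cases \(j'<j_{k'+1}\le j_h\), so \(b<3^JM_h\).  Fix one of
the cases.  Call an integer \(b\le n\) a \emph{candidate} if it lies
in some \(B_{j'}\) belonging to that case and \(n-b\) reduces modulo
\(M_h\) into \(X_k(j_h)\).  Condition on all the draws \(\theta'\)
and on the draws \(\theta_{k,i}\) with \(i\le h\).  This determines
the candidates.

There are \(O(\log M_k)\) scales \(j'\le j\).  Applying
Lemma~\ref{lem:count}(b) to each, with \(t=j'\), bounds the number of
candidates by
\[
 O(\log M_k)\quad\text{if }h=k-1,\qquad
 O\bigl((m_{k-4}m_{k-3})^{1/2}\log M_k\bigr)\quad\text{if }h=k-3 .
\]
Say that a candidate \emph{survives} if \(n-b\) reduces modulo \(M_k\)
into \(X_k(j_k)\).  Every far representation comes from a survivor.
Survival imposes one condition in each block \(i\) with \(h<i\le k\),
and each involves a new uniform draw.  Its probability is
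\[
 \prod_{i=h+1}^{k}\frac{|U_i|}{m_i}\ll(m_{h+1}\cdots m_k)^{-1/2}.
\]
By \eqref{eq:sizes}, the conditional expected number of survivors
is, in either case,
\begin{equation}\label{eq:survivors}
 O\bigl(m_k^{-1/2}\log M_k\bigr)\le M_k^{-\delta/3}
\end{equation}
for all large \(k\).

Divide the candidates into at most \(3^J+1\) groups according to the
value of \(\lfloor(n-b)/M_h\rfloor\).  Within a group, the integers
\(n-b\) are distinct modulo \(M_h\).  They therefore use different
draws \(\theta_{k,i}(\cdot)\) for every \(i>h\), and they survive
independently.  Put \(R=\lceil12/\delta\rceil\).  By
\eqref{eq:survivors} and Lemma~\ref{lem:tails}, a given group contains
\(R\) or more survivors with probability at most \(M_k^{-4}\).

At level \(k\) there are \(O(\log M_k)\) scales \(j\) and
\(O(M_k^{1+\delta})\) relevant integers \(n\).  The probability that
some group at this level has \(R\) or more survivors is thus
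\(O(M_k^{-2})\), which is summable.  By the Borel--Cantelli lemma,
almost surely only finitely many levels are exceptional, and these
affect only finitely many \(n\).  Together with the bound for near
representations, this shows that almost surely
\begin{equation}\label{eq:bounded}
 r_{A^\ast,B^\ast}(n)=O(1)\qquad\text{for all large }n.
\end{equation}

We next compare the distributions of the two sets.  Let \(j\) be a
scale of level \(k\).  A \emph{cell} of scale \(j\) is an interval
\[
 I=[cM_{k-w},(c+1)M_{k-w})\subseteq[0,Q_{j+J}),\qquad c\in\Nzero .
\]
All integers in a cell have the same digits above block \(k-w\).
If these digits violate \eqref{eq:c2}, or if their common quotient by
\(Q_j\), rounded down, is not in \(\mathcal L_j\), then \(I\) meets
neither \(A_j\) nor \(B_j\).  Call the other cells \emph{admissible}.

An admissible cell contains exactly \(q(0,j_{k-w})\) integers
satisfying \eqref{eq:c1}.  Such an integer lies in \(A_j\) precisely
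when it satisfies \eqref{eq:c3} and \eqref{eq:c5} with \(t=j\).  This
has probability \(1/q'(j_{k-4},j)\).  Distinct integers in the cell
have distinct residues modulo \(M_{k-w}\), so they use different
draws, and these events are independent.  The same reasoning applies
to \(B_j\).  Hence \(|A_j\cap I|\) and \(|B_j\cap I|\) are sums of
independent indicators with means
\[
 \frac{q(0,j_{k-w})}{q'(j_{k-4},j)}
 \qquad\text{and}\qquad
 \frac{q'(0,j_{k-w})}{q(j_{k-4},j)} .
\]
By \eqref{eq:balance}, both means are within an absolute constant
factor of
\[
 \Bigl(\frac{M_{k-w}M_{k-4}}{Q_j}\Bigr)^{1/2}
 \ge\Bigl(\frac{M_{k-w}M_{k-4}}{M_{k+1}}\Bigr)^{1/2}
 \gg M_k^{\delta/2}.
\]
Here we used \eqref{eq:sizes} and the inequality
\[
 (1+\delta)^{-w}+(1+\delta)^{-4}-(1+\delta)
 \ge6\delta+(1-4\delta)-(1+\delta)=\delta .
\]
Level \(k\) has \(O(M_k^2)\) pairs \((j,I)\).  Lemma~\ref{lem:tails}
and the Borel--Cantelli lemma therefore give an absolute integer
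\(K\) such that, almost surely,
\begin{equation}\label{eq:comparable}
 |A_j\cap I|\le K|B_j\cap I|,\qquad |B_j\cap I|\le K|A_j\cap I|
\end{equation}
for all large scales \(j\) and all cells \(I\) of scale \(j\).

Fix an outcome satisfying \eqref{eq:bounded} and
\eqref{eq:comparable}.  Choose an integer \(n_0\) beyond which
\eqref{eq:cover} applies, and which exceeds all elements of the
finitely many scales where \eqref{eq:comparable} fails.  Put
\[
 A^\circ=A^\ast\cup\{0,\ldots,n_0\},\qquad
 B^\circ=B^\ast\cup\{0,\ldots,n_0\}.
\]
The added elements increase each representation count by at most
\(2(n_0+1)\).  Thus \(r_{A^\circ,B^\circ}\) is positive and bounded on
\(\Nzero\).  In the rest of this section, constants may also depend
on the chosen outcome.

In each cell satisfying \eqref{eq:comparable}, choose a map from
\(A_j\cap I\) to \(B_j\cap I\) with fibers of size at most \(K\).
Define \(f:A^\circ\to B^\circ\) by \(f(a)=a\) for \(a\le n_0\).  For
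\(a>n_0\), choose a scale \(j\) with \(a\in A_j\) and use the map in
its cell.  By \eqref{eq:range}, an integer belongs to at most \(J\)
of the sets \(B_j\), so the fibers of \(f\) have size at most
\(JK+1\).  Define \(f':B^\circ\to A^\circ\) in the same way.
A cell of level \(k\) has length \(M_{k-w}\ll M_k^{7\delta}\), by
\eqref{eq:w}, and the elements of \(A_j\) and \(B_j\) are at least
\(M_k\).  Hence every pair \((a,b)\) of the form \((a,f(a))\) or
\((f'(b),b)\) satisfies
\begin{equation}\label{eq:short}
 |a-b|\ll\bigl(1+\min(a,b)\bigr)^{7\delta}.
\end{equation}

Put \(D=JK+2\).  Form a bipartite multigraph on \(A^\circ\) and
\(B^\circ\) by taking \(D\) copies of each edge \((a,f(a))\) and
\(D\) copies of each edge \((f'(b),b)\).  All degrees lie in
\([D,D^2]\).  For each vertex choose a subset of
\(\{0,\ldots,D^2-1\}\) whose size is its degree.  Call this set
\(E(a)\) for \(a\in A^\circ\) and \(E'(b)\) for \(b\in B^\circ\), and
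require that
\[
 E(a)\supseteq\{0,1,\ldots,D-1\},\qquad
 E'(b)\supseteq\{0,D,\ldots,(D-1)D\}.
\]
Our final sets are
\[
 A=\{D^2a+e:a\in A^\circ,\ e\in E(a)\},\qquad
 B=\{D^2b+e:b\in B^\circ,\ e\in E'(b)\}.
\]
Each sumset \(E(a)+E'(b)\) contains \(\{0,\ldots,D^2-1\}\) and lies in
\([0,2D^2)\).  Writing \(n'=\lfloor n/D^2\rfloor\), we obtain
\begin{equation}\label{eq:final-r}
 r_{A^\circ,B^\circ}(n')\le r_{A,B}(n)
 \le D^2\bigl(r_{A^\circ,B^\circ}(n')+r_{A^\circ,B^\circ}(n'-1)\bigr).
\end{equation}
This proves the first assertion of \eqref{eq:main}.

Assign the elements of \(E(a)\) bijectively to the edges at \(a\),
and do the same at each \(b\).  The edges then define a bijection
between \(A\) and \(B\), and matched elements still satisfy
\eqref{eq:short}.  The partners of \(a_1,\ldots,a_\nu\) are \(\nu\)
distinct elements of \(B\), so
\(b_\nu\le a_\nu+O((1+a_\nu)^{7\delta})\).  The same holds with the
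sets interchanged.  Therefore
\[
 |a_\nu-b_\nu|\ll\bigl(1+\min(a_\nu,b_\nu)\bigr)^{7\delta}.
\]
Every nonnegative integer below \(\min(a_\nu,b_\nu)\) is one of the
sums \(a_\lambda+b_\mu\) with \(\lambda,\mu<\nu\).  Hence
\(\min(a_\nu,b_\nu)\le(\nu-1)^2\), and
\[
 |a_\nu-b_\nu|\ll\nu^{14\delta}=\nu^\eps .
\]
Finally, the \(\nu^2\) sums with \(\lambda,\mu\le\nu\) are at most
\(a_\nu+b_\nu\), and each value occurs a bounded number of times.
So \(\nu^2\ll a_\nu+b_\nu+1\).  With the preceding two bounds, this
gives \(a_\nu\asymp b_\nu\asymp\nu^2\) for large \(\nu\).
\qed

\section{The dependence on \texorpdfstring{\(\eps\)}{epsilon}}
\label{sec:limits}

Theorem~\ref{thm:main} covers every positive exponent.  Reaching
the exponent zero would decide the original problem for one set.

\begin{proposition}\label{prop:zero}
The Erd\H{o}s--Tur\'an conjecture is false if and only if there are
infinite sets \(A,B\subseteq\Nzero\) such that \(a_\nu-b_\nu\) is
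bounded and \(r_{A,B}\) is bounded and eventually positive.
\end{proposition}

\begin{proof}
A counterexample to the conjecture gives such a pair with \(A=B\).
Conversely, suppose that \(|a_\nu-b_\nu|\le H\) and \(r_{A,B}\le C\).
Replacing the second summand \(a_\mu\) by \(b_\mu\) shows that
\[
 r_{A,A}(n)\le\sum_{|h|\le H}r_{A,B}(n+h)\le(2H+1)C .
\]
The same bound holds for \(r_{B,B}\).  For \(S=A\cup B\), it follows
that
\[
 r_{A,B}(n)\le r_{S,S}(n)\le(4H+4)C ,
\]
so \(S\) is a counterexample.
\end{proof}

Within our model, the constant in Theorem~\ref{thm:main} must grow
as \(\eps\) decreases.  By \eqref{eq:w}, the parameter \(w\) has order
\(\eps^{-1}\log(1/\eps)\), and each of the \(w-4\) shared blocks allows
an exchange of digits between the two summands.

\begin{proposition}\label{prop:growth}
The sets \(A,B\) constructed above satisfy
\[
 \limsup_{n\to\infty}r_{A,B}(n)\ge2^{w-4}.
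\]
\end{proposition}

\begin{proof}
Let \(j\) be a scale of level \(k\).  For \(k-w<i\le k-4\), we have
\(m_i>1\), so \(P_i\) contains two distinct elements
\(u_i,v_i\in[0,m_i)\).  Choose \(n\in(Q_{j+J-1},Q_{j+J}]\) with
\[
 n\equiv\sum_{k-w<i\le k-4}(u_i+v_i)M_{i-1}\pmod{M_{k-4}}.
\]
Take \(x_i=y_i=0\) for \(i\le k-w\), and let \((x_i,y_i)\) be either
\((u_i,v_i)\) or \((v_i,u_i)\) in each shared block.  This gives
\(2^{w-4}\) distinct solutions modulo \(M_{k-4}\).  Each lifts to a
solution modulo \(Q_j\) by Lemma~\ref{lem:count}(a), and then to a
representation of \(n\) as in \eqref{eq:cover}.  Hence
\(r_{A,B}(D^2n)\ge2^{w-4}\) by \eqref{eq:final-r}.  Letting \(j\) tend
to infinity completes the proof.
\end{proof}

\end{document}
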